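\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{assumption}[thm]{Assumption}
\newcommand{\bR}{\mathbb R}\newcommand{\bZ}{\mathbb Z}
\newcommand{\bE}{\mathbb E}\newcommand{\bP}{\mathbb P}
\newcommand{\cD}{\mathcal D}\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}\newcommand{\cL}{\mathcal L}
\newcommand{\cQ}{\mathcal Q}\newcommand{\cW}{\mathcal W}
\newcommand{\sfc}{\mathsf c}\newcommand{\sfs}{\mathsf s}
\newcommand{\sfC}{\mathsf C}\newcommand{\sfD}{\mathsf D}
\newcommand{\sfJ}{\mathsf J}\newcommand{\sfA}{\mathsf A}
\newcommand{\fn}{\mathfrak n}\newcommand{\fh}{\mathfrak h}
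\newcommand{\rd}{\mathrm d}\newcommand{\ri}{\mathrm i}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\sgn}{sgn}

\title{Absence of a Fermi Surface for One-Dimensional Fermions at Arbitrary Coupling}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the ground state of spinless fermions on a circle with a convex repulsive pair potential. For a class of potentials that contains all power laws $r^{-s}$ with $s>1$ and screened Coulomb potentials, we prove that the momentum distribution has no jump in the thermodynamic limit. This holds at every density and every positive coupling constant. For models without an exact solution, this failure of Fermi liquid theory was previously known only at weak coupling. The proof transfers the gap comparison for Dyson Brownian motion from \cite{AH} to the ground state diffusion, and combines it with a positivity property of the one-body density matrix.
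\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}\label{s:intro}

\subsection{Preface}

In 1963 \cite{Lut}, Luttinger proposed a solvable model to test whether the Fermi surface survives interactions in one dimension. For free spinless fermions of density $\rho$, the mean occupation number of the momentum $k$ in the ground state is
\begin{align*}
n(k)=\mathbf 1_{|k|<\pi\rho}.
\end{align*}
In a Fermi liquid, interactions reduce the jump of $n$ but do not remove it; this has been proved for certain two-dimensional models \cite{FKT}. In Luttinger's model, solved by Mattis and Lieb \cite{ML}, the jump disappears. Haldane \cite{Hal} conjectured that this is the general behavior of interacting one-dimensional Fermi fluids.

Beyond solvable models, such as Luttinger's and the inverse square gas \cite{Sut}, the conjecture has been treated by the constructive renormalization group. Benfatto, Gallavotti, Procacci and Scoppola \cite{BGPS} established the anomalous Fermi surface for spinless fermions in the continuum with a weak, short-range interaction. Haldane's relations for weakly interacting lattice models were proved in \cite{BM,BFM}. These works rely on convergent expansions in the coupling. Far from the free fermion point, convergence to the Gaussian free field was recently proved for the six-vertex model \cite{DKLM}, but that model is integrable, and the result concerns the height function rather than the fermion field. As far as we know, the following question has remained open: \emph{does the Fermi surface of a non-solvable one-dimensional gas disappear when the interaction is not small?}

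We answer it affirmatively for a class of convex repulsions, at all densities and all coupling strengths. The class contains dipolar, van der Waals and screened Coulomb repulsions. For a larger class of convex potentials, we show that a jump can only occur at $|k|=\sfc$, where $\sfc$ is the sound velocity, and only if $\sfc\le\pi\rho$. Haldane's theory also predicts the power law that replaces the jump. We do not determine that power.

Our starting point is the gap comparison of Aggarwal and Huang \cite[Lemma 2.10]{AH}; a related monotonicity was used by Tsai \cite{Tsa}. It states that the gaps of Dyson Brownian motion can only grow when some particles are sent to infinity. The ground state of our gas defines a diffusion, which is circular Dyson Brownian motion for free fermions and has no explicit drift otherwise. We show that the comparison survives: the drift of each gap is at most that of an isolated pair (Lemma \ref{l:compare}). This one-sided bound yields a Hardy inequality, uniform in the number of particles, for perturbations of the trajectories at fixed noise (Lemma \ref{l:hardy}). That inequality is what allows us to linearize the system in spite of the exclusion of collisions.

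We then homogenize the linearized system, and find that a long density wave excites a single frequency. This step is modeled on the treatment of convex gradient models in \cite{NS,GOS,AW}. Adapted perturbations, as in the control representation of \cite{BD}, take the place of the Helffer--Sj\"ostrand operator used there. It follows that certain combinations of density and current almost annihilate the ground state. Their commutators with the fermion field are explicit. From this we deduce that each scaling limit of the one-body density matrix stays positive definite when multiplied by a small power of the distance, which excludes a jump. The idea that conservation laws force the anomaly goes back to \cite{DL}, and the algebra behind our positivity argument is that of bosonization \cite{ML,Hal}. We use only a part of that algebra, which we can justify for the microscopic model.

\subsection*{Notation.}
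We write $\widehat f(q)=\int f(x)e^{-\ri qx}\rd x$, and $\|\cdot\|_a$ for the $L^a$ norm of a random variable. For a sequence $\xi$ we set $\nabla\xi_j=\xi_{j+1}-\xi_j$. For $N$-periodic sequences, $\xi\cdot\eta=\sum_{j=1}^N\xi_j\eta_j$ and $|\xi|^2=\xi\cdot\overline\xi$. Time derivatives are denoted by dots, $\partial_j=\partial/\partial x_j$, and $\partial F=(\partial_jF)_j$. A distribution $\cG$ on $\bR$ is positive definite if $\iint\cG(x-y)\overline{h(x)}h(y)\rd x\rd y\ge0$ for all $h\in C_c^\infty(\bR)$.

\subsection*{Organization.}
Section \ref{s:results} states the theorems. Section \ref{s:prelim} develops the gap comparison and derives linear response identities, rigidity and the thermodynamic limit. Section \ref{s:proof} contains the homogenization and positivity arguments, and Section \ref{s:examples} treats specific potentials.

\subsection{Main Results}\label{s:results}

Throughout, $N\ge3$ is odd. We lift a configuration of $N$ points on $\bR/L\bZ$ to an increasing sequence $(x_j)_{j\in\bZ}$ with $x_{j+N}=x_j+L$, and consider
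\begin{align}\label{e:H}
H=-\frac12\sum_{j=1}^N\partial_j^2+V,\qquad V=\sum_{j=1}^N\sum_{r\ge1}v(x_{j+r}-x_j).
\end{align}
This operator is defined by its quadratic form on the antisymmetric $H^1$ functions on $(\bR/L\bZ)^N$ that have finite potential energy.

\begin{assumption}\label{a:v}
The function $v\in C^2(0,\infty)$ tends to zero at infinity, and $v''$ is nonnegative and nonincreasing. There are constants $\sfs>1$ and $\sfC>0$ such that $v''(r)\le\sfC r^{-2-\sfs}$ for $r\ge1$, and
\begin{align*}
r^2v''(r)\le\sfC(1+v(r)),\qquad v(r)\le\sfC(1+r|v'(r)|),\qquad\text{for }r\le1.
\end{align*}
\end{assumption}

The normalized ground state $\Psi$ of $H$ is unique up to a phase. Let $a(\cdot)$ and $a^*(\cdot)$ be the annihilation and creation operators. For $k\in(2\pi/L)\bZ$, the occupation number is $n_N(k)=\|a(L^{-1/2}e^{\ri kx})\Psi\|^2\in[0,1]$. We measure its jump at $k\in\bR$, on the scale $\delta$, by
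\begin{align*}
Z_N(k,\delta)=\frac{2\pi}{L\delta}\bigg(\sum_{k-\delta\le k'<k}n_N(k')-\sum_{k\le k'<k+\delta}n_N(k')\bigg).
\end{align*}

\begin{thm}\label{t:main}
Suppose that Assumption \ref{a:v} holds and that
\begin{align}\label{e:steep}
2rv''(r)+3v'(r)>0,\qquad\text{for all }r>0.
\end{align}
Fix $\rho>0$ and let $L=N/\rho$. Then, for every compact set $\cK\subset\bR$,
\begin{align}\label{e:nojump}
\lim_{\delta\to0}\,\limsup_{N\to\infty}\,\sup_{k\in\cK}|Z_N(k,\delta)|=0.
\end{align}
\end{thm}

In particular, every weak limit point $n$ of the $n_N$ satisfies $\delta^{-1}\int_0^\delta(n(k-q)-n(k+q))\rd q\to0$ at every $k$, so it has no jump. The hypotheses are unchanged if $v$ is multiplied by a positive constant.

Let $\sigma_N(\ell)$ be the ground state energy per particle when $L=N\ell$. We will see in Proposition \ref{p:mode} that $\sigma=\lim\sigma_N$ exists and is $C^2$, with $\sigma''>0$. The sound velocity at density $\rho$ is
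\begin{align*}
\sfc=\rho^{-1}\sqrt{\sigma''(1/\rho)}.
\end{align*}

\begin{thm}\label{t:general}
Suppose that Assumption \ref{a:v} holds, fix $\rho>0$, and let $L=N/\rho$. Then \eqref{e:nojump} holds for every compact set $\cK\subset\bR\setminus\{-\sfc,\sfc\}$. If $\sfc>\pi\rho$, it holds for every compact set $\cK\subset\bR$.
\end{thm}

Thus a jump at $\pm\pi\rho$ forces the Luttinger parameter $\pi\rho/\sfc$ to equal one. The case $v=0$, where $\sfc=\pi\rho$, shows that this exception is needed.

\section{Preliminaries}\label{s:prelim}

Assumption \ref{a:v} is in force from now on.

\subsection{The Ground State Diffusion}

Write $\ell=L/N$, $g_j=x_{j+1}-x_j$ and $d_r=x_r-x_0$. Let $\phi_j$ be $x_j-j\ell$ minus its average over a period. The map $g\mapsto\phi$ identifies the simplex $\Sigma=\{g\in(0,\infty)^N:\sum g_j=L\}$ with a convex domain in the zero-sum hyperplane, and $\partial_j=\partial_{g_{j-1}}-\partial_{g_j}$. Antisymmetric $H^1$ functions vanish at collisions, and a cyclic relabeling is an even permutation since $N$ is odd. Hence, on ordered configurations, $\Psi$ is a multiple of the positive normalized principal Dirichlet eigenfunction $\psi$ of \eqref{e:H} on $\Sigma$.

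We first regularize the potential. Fix a smooth probability density $\beta$ supported in $[1,2]$, and for $\eps\le1$ set
\begin{align*}
v_\eps''(r)=\int(v''(r+\eps z)-\eps)_+\beta(z)\rd z,\qquad v_\eps(r)=\int_r^\infty(t-r)v_\eps''(t)\rd t.
\end{align*}
Then $v_\eps$ is smooth on $[0,\infty)$, has bounded support, and satisfies $v_\eps''\ge0\ge v_\eps'''$. As $\eps\downarrow0$, the functions $v_\eps,-v_\eps',v_\eps''$ increase to $v,-v',v''$, locally uniformly on $(0,\infty)$. For fixed $N$ and $L$, the ground states are bounded in $H^1$. By compactness, Fatou's lemma and uniqueness, they converge in $L^2$ to the ground state for $v$, and their energies converge too.

\begin{definition}
An \emph{approximating sequence} is a sequence of systems with $N\to\infty$, with $\ell\to\ell_*\in(0,\infty)$, and with pair potentials $w=v_\eps$, where $\eps\to0$.
\end{definition}

We work along such a sequence and suppress its index. Thus $H,V,\Psi,\psi,\sigma_N,n_N$ now refer to $w$. Constants $C,c>0$ are uniform along the sequence, whereas $C_N,c_N$ need not be. There is an integer $m\ge2$ such that, for all $r>0$,
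\begin{align}\label{e:wbounds}
w''(r)\le v''(r)\le C(1+r^{-2m}),\qquad r^2w''(r)\le C\big(w(r)+(1+r)^{-\sfs}\big).
\end{align}
Only $r\le1$ needs comment. Integrating $r^2v''\le\sfC(1+v)$ gives $r|v'|\le C(1+v)$, so $v$ grows at most like a power at zero. This gives the first bound. For the second, $r^2w''(r)\le C+C\int v(r+\eps z)\beta(z)\rd z$, and this integral exceeds $w(r)$ by at most $\int_0^\infty t\min\{v''(t),1\}\rd t<\infty$.

Let $U=-\log\psi$, viewed as a function of all $N$ gaps, so that $L=\sum g_j$ may vary. Set $u_j=-\partial_jU$ and $\cL=\sum_j(\frac12\partial_j^2+u_j\partial_j)$. The eigenvalue equation is
\begin{align}\label{e:HJ}
\frac12|\partial U|^2-\frac12\sum_j\partial_j^2U=V-N\sigma_N(L/N).
\end{align}

\begin{lem}\label{l:reg}
The function $U$ is smooth, and the following statements hold.
\begin{enumerate}
\item Let $U_0=-\sum_{j=1}^N\sum_{r=1}^{N-1}\log(x_{j+r}-x_j)$. The first and second derivatives of $U-U_0$ in the gap variables are bounded on $\Sigma$.
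\item The Hessian of $U$ along $\Sigma$ is at least $c_N$.
\item If $X$ is smooth on $\overline\Sigma$, $\int X\psi^2=0$ and $\omega\in\bR$, then the mean zero solution $F$ of $(\cL+\ri\omega)F=-X$ is smooth in $\Sigma$ and has bounded gradient.
\end{enumerate}
\end{lem}

\begin{proof}
After rescaling, $\overline\Sigma$ is the space of conjugacy classes of $\mathrm{SU}(N)$, and the quotient map is Lipschitz. Let $\psi_0=\prod_{1\le i<j\le N}\sin(\pi(x_j-x_i)/L)$. By the formula for the radial part of the Laplacian, $\psi/\psi_0$ is the ground state of a Schr\"odinger operator on $\mathrm{SU}(N)$. Its potential is Lipschitz and depends smoothly on $L$ in the Lipschitz norm. By Schauder estimates and perturbation theory for a simple eigenvalue, $\psi/\psi_0$ is positive, belongs to $C^{2,1/2}$, and is smooth in $L$ in that norm. Restricting to the diagonal torus gives (1), since $\sin(\pi z)/(z(1-z))$ is smooth and positive on $[0,1]$. Schauder estimates on $\mathrm{SU}(N)$ also give (3), and interior regularity gives the smoothness claims. Statement (2) follows from \cite[Theorem 1.5]{AC}: for a convex potential on a convex domain of diameter $D$, minus the logarithm of the principal Dirichlet eigenfunction has Hessian at least $\pi^2/D^2$.
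\end{proof}

We realize all systems on one probability space, generated by the increments of independent two-sided Brownian motions $(B_j)_{j\in\bZ}$. Let $\cF_t$ be generated by the increments before time $t$. The \emph{ground state diffusion} is
\begin{align}\label{e:SDE}
\rd x_j=u_j\rd t+\rd B_j,\qquad |j|<N/2.
\end{align}
Its drift differs by a bounded function from that of circular Dyson Brownian motion with $\beta=2$, so there are no collisions. By Lemma \ref{l:reg}(2), the gaps of two solutions approach each other exponentially fast. Starting in the remote past, we obtain an adapted, reversible gap process with one-time law $\psi^2$.

We call a family $Z_j(t)$ \emph{stationary} if it is obtained from an $\cF_0$-measurable variable $Z_0(0)$ by shifting the driving noise by $t$ in time and by $j$ in the index. For a finite system the index is shifted cyclically. The families $g_j(t)$ and $u_j(t)$ are stationary.

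We will also use the Lyons--Zheng decomposition \cite{LZ}. It is obtained by subtracting from \eqref{e:SDE} the same equation for the reversed process, which cancels the drift. It shows that the increments of a linear function of the gaps, from a fixed time and in either direction, are the average of two (dependent) Brownian motions, each having the variance of the martingale part. The center of mass is an independent Brownian motion of variance $t/N$. In particular, $\|x_j(t)-x_j(0)\|_6\le C\sqrt t$.

\subsection{Gap Comparison}

Let $\varphi''=w\varphi$ with $\varphi(0)=0$ and $\varphi'(0)=1$. Set $b=\varphi'/\varphi$ and $\alpha=-b'=b^2-w$. The gap of an isolated pair of particles, at zero energy, has drift $2b$. The next lemma is the analog, at the level of drifts, of \cite[Lemma 2.10(2)]{AH} with all but two particles at infinity.

\begin{lem}\label{l:compare}
For each $j$, we have $u_{j+1}-u_j\le2b(g_j)$ on $\Sigma$.
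\end{lem}

\begin{lem}\label{l:pair}
For all $r>0$, we have $1/r\le b(r)\le2/r+\sqrt{w(r/2)}$ and
\begin{align}\label{e:alpha}
\alpha'\le0,\qquad\alpha''+2b\alpha'=2\alpha^2-w'',\qquad\alpha(r)\ge c(1+r)^{-3}.
\end{align}
Let $\fh(r)=r^{-4}(1+r)^{-2}$. For each $\delta>0$, far enough along the sequence we have $\alpha^2\ge c\fh$ on $[\delta,\infty)$, where $c$ does not depend on $\delta$.
\end{lem}

\begin{proof}[Proof of Lemma \ref{l:pair}]
Convexity of $\varphi$ gives $b\ge1/r$. With $z^2=w(r/2)$ we have $b'\le z^2-b^2$ on $[r/2,r]$, so $b(r)\le z\coth(zr/2)\le z+2/r$. Since $\alpha'=-2b\alpha-w'$, we have $(\varphi^2\alpha)'=-w'\varphi^2\ge0$, and so $\alpha\ge\varphi^{-2}>0$. Differentiating the formula for $\alpha'$ gives the identity in \eqref{e:alpha}, and then
\begin{align*}
\alpha'''+2b\alpha''-6\alpha\alpha'=-w'''\ge0.
\end{align*}
Thus $\alpha'$ has no positive local maximum. It is negative near zero and beyond the support of $w$, so $\alpha'\le0$. Equivalently, $\alpha\ge|w'|/(2b)$.

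We have $b(r)\le C_0r^{-1/2}$ for $r\ge1$. With $r'=4C_0^2r^2$, this gives $r'\alpha(r)\ge b(r)-b(r')\ge1/(2r)$. Together with monotonicity, this proves the last bound in \eqref{e:alpha}.

It remains to prove $\alpha\ge cr^{-2}$ for $\delta\le r\le r_0$, where $r_0$ is a small constant. If $w\le b^2/2$, then $\alpha\ge b^2/2\ge r^{-2}/2$. Otherwise $w>r^{-2}/2\ge4\sfC$. Far enough along the sequence $w\le\sfC(2+r|w'|)$ on $[\delta,1]$, so $w\le2\sfC r|w'|$. Then $\alpha\ge|w'|/(2b)\ge b/(8\sfC r)\ge r^{-2}/(8\sfC)$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{l:compare}]
Let $W=u_{j+1}-u_j-2b(g_j)$. Direct differentiation gives $(\partial_j-\partial_{j+1})U_0\le2/g_j$. Hence $W\le C_N$, by Lemma \ref{l:reg}(1) and the bound $b\ge1/r$. Differentiating \eqref{e:HJ} gives $\cL u_j=\partial_jV$. Since $w$ is convex,
\begin{align*}
(\partial_{j+1}-\partial_j)V=2w'(g_j)&+\sum_{i<j}\big(w'(x_{j+1}-x_i)-w'(x_j-x_i)\big)\\
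&+\sum_{i>j+1}\big(w'(x_i-x_j)-w'(x_i-x_{j+1})\big)\ge2w'(g_j).
\end{align*}
Also $\cL[2b(g_j)]=2b''+2(u_{j+1}-u_j)b'=2w'-2\alpha W$. Therefore $\cL W\ge2\alpha(g_j)W$, and $\cL W_+^3\ge6\alpha(L)W_+^3$. As $W_+^3$ is bounded and stationary along \eqref{e:SDE}, It\^o's formula forces $\bE W_+^3=0$.
\end{proof}

We apply the comparison to perturbations of the trajectories.

\begin{definition}
A \emph{field} is a family $(\xi_j(t))_{j\in\bZ}$ of adapted, locally absolutely continuous, complex processes. We set $\cD_0\xi(j,t)=\dot\xi_j$ and $\cD_r\xi(j,t)=w''(x_{j+r}-x_j)^{1/2}(\xi_{j+r}-\xi_j)$ for $r\ge1$. With $\langle\cD\xi,\cD\eta\rangle=\sum_{r\ge0}\cD_r\xi\,\overline{\cD_r\eta}$, define
\begin{align*}
\cE(\xi,\eta)=\bE\langle\cD\xi,\cD\eta\rangle(0,0),\qquad\cQ(\xi,\eta)=\bE\int\sum_{j\in\bZ}\langle\cD\xi,\cD\eta\rangle(j,t)\rd t.
\end{align*}
A field is \emph{admissible}, with slope $s_\xi\in\bR$, if $\xi_j-s_\xi j$ is $N$-periodic and $\bE[|\xi_j|^2+|\dot\xi_j|^2+g_j^{-4}|\nabla\xi_j|^2]$ is locally integrable in time. It has \emph{type} $(p,\omega)$ if $e^{-\ri(pj+\omega t)}(\xi_j-s_\xi j)$ is stationary. Here $p\in(2\pi/N)\bZ\cap[-\pi,\pi]$, and we require $s_\xi=0$ unless $p=\omega=0$.
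\end{definition}

\begin{lem}\label{l:hardy}
If $\xi$ is admissible, the values of $g_j^{-2}|\nabla\xi_j|^2$ at stopping times in a bounded interval are uniformly integrable. If moreover $\xi$ has a type, then
\begin{align}\label{e:hardy}
\bE\big[\alpha(g_0)^2|\nabla\xi_0|^2\big]\le4\cE(\xi,\xi).
\end{align}
\end{lem}

\begin{proof}
Write $g=g_j$ and $\zeta=\nabla\xi_j$. By Lemma \ref{l:compare}, the drift of $g^2$ is at most $C_N$. Let $\tau$ be a stopping time and $r=g(\tau)$. If $c_N$ is small, then $g\le2r$ on $I=[\tau,\tau+c_Nr^2]\subset[\tau,\tau+1]$ with conditional probability at least $1/2$. On this event we use $|\zeta(\tau)|^2\le2|I|^{-1}\int_I|\zeta|^2+2|I|\int_I|\dot\zeta|^2$, and obtain
\begin{align*}
g(\tau)^{-2}|\zeta(\tau)|^2\le C_N\,\bE\bigg[\int_\tau^{\tau+1}\big(g^{-4}|\zeta|^2+|\dot\zeta|^2\big)\rd t\,\bigg|\,\cF_\tau\bigg].
\end{align*}
This proves the first claim. Since $\alpha'\le0$, Lemma \ref{l:compare} and \eqref{e:alpha} give $\cL\alpha(g)\ge\alpha''+2b\alpha'=2\alpha^2-w''$. The drift of $\alpha(g)|\zeta|^2$ is therefore at least
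\begin{align*}
(2\alpha^2-w'')|\zeta|^2-2\alpha|\zeta||\dot\zeta|\ge\alpha^2|\zeta|^2-w''|\zeta|^2-|\dot\zeta|^2.
\end{align*}
The process $\alpha(g)|\zeta|^2$ is stationary, and $\alpha(g)\le C_Ng^{-2}$. By localization and the first claim, the right side has nonpositive expectation. Finally, $\bE|\dot\zeta|^2\le4\bE|\dot\xi_0|^2$.
\end{proof}

\subsection{Linear Response and Rigidity}

\begin{lem}\label{l:response}
Consider either of the following two cases.
\begin{enumerate}
\item $X,F,\omega$ are as in Lemma \ref{l:reg}(3), with $X((g_{j+1})_j)=e^{-\ri p}X(g)$, and $s=0$.
\item $X=F=0$, $p=\omega=0$ and $s=1$.
\end{enumerate}
There is an admissible field $\xi$ of type $(p,\omega)$ and slope $s$ such that, for every admissible $\eta$ of the same type and slope,
\begin{align}\label{e:response}
\cE(\xi,\xi)=\bE|\partial_0F|^2+s\sigma_N''(\ell),\qquad\cE(\xi,\eta)=\bE[\partial_0X\,\overline{\eta_0}]+s\sigma_N''(\ell).
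\end{align}
If instead $\eta$ is supported in a deterministic bounded subset of $\bZ\times\bR$, and its $N$-periodization is admissible, then
\begin{align}\label{e:local}
\cQ(\xi,\eta)=\bE\int e^{\ri\omega t}\sum_j\partial_jX\,\overline{\eta_j}\,\rd t.
\end{align}
\end{lem}

\begin{proof}
Let $A[\xi,\eta]$, $A_0[\xi,\eta]$ and $V''[\xi,\eta]$ be the bilinear Hessians of $U$, $U_0$ and $V$ in the gap variables, evaluated on $\nabla\xi$ and $\nabla\eta$. Define the periodic, zero-sum vector $A\xi$ by $A\xi\cdot\eta=A[\xi,\eta]$ for periodic $\eta$. Put $|\xi|_*^2=\sum_{j=1}^Ng_j^{-2}|\nabla\xi_j|^2$. By Lemma \ref{l:reg}, for periodic zero-sum $\chi$,
\begin{align}\label{e:Abounds}
|A[\xi,\eta]|\le C_N|\xi|_*|\eta|_*,\qquad A[\chi,\overline\chi]\ge c_N\big(|\chi|_*^2+|\chi|^2\big).
\end{align}
Differentiating \eqref{e:HJ} twice gives $(\cL A)[\xi,\eta]=A\xi\cdot A\eta-V''[\xi,\eta]+N\sigma_N''s_\xi s_\eta$. So, for fields $\xi$ and $\eta$, the drift of $A[\xi,\eta]$ is
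\begin{align}\label{e:drift}
(\dot\xi+A\xi)\cdot(\dot\eta+A\eta)-\dot\xi\cdot\dot\eta-V''[\xi,\eta]+N\sigma_N''s_\xi s_\eta.
\end{align}

Let $\Gamma=e^{\ri\omega t}\partial F$, which is bounded. We define $\xi_j=sj+\chi_j$, with $\chi$ periodic and zero-sum, by solving $\dot\xi+A\xi=\Gamma$ from time $-\infty$. Duhamel's integral converges by \eqref{e:Abounds}, because $\psi\le C_Ng_j$ implies $\bE g_j^{-2}<\infty$. The solution has type $(p,\omega)$. Again by \eqref{e:Abounds},
\begin{align*}
\frac{\rd}{\rd t}|\chi|^2\le-c_N\big(|\chi|_*^2+|\chi|^2\big)+C_N\sum_{j=1}^Ng_j^{-2}.
\end{align*}
Hence $\bE|\xi|_*^2$ and $\bE\sup_{[0,1]}|\chi|^2$ are finite. The process $A[\xi,\overline\xi]$ is then integrable at time zero. It is at least $-C_N(1+|\chi|^2)$, as $A_0\ge0$. By \eqref{e:drift}, its drift is at most $C_N-|\dot\xi|^2$. Localization gives $\dot\xi\in L^2$, and so $A\xi$ and $A_0\xi$ belong to $L^2$.

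To check admissibility, choose $i$ with $g_i\ge\ell$. The terms of $A_0$ whose pair straddles this gap have bounded coefficients. The other terms form a graph Laplacian $A_1$ on $\{i+1,\dots,i+N\}$ with positive weights, and $A_1\xi\in L^2$. For real $\xi$ and $i<j<i+N$, summing $A_1\xi$ over a superlevel set of $\xi$ that separates $j$ from $j+1$ gives $g_j^{-2}|\nabla\xi_j|\le\sum_l|(A_1\xi)_l|$. We apply this to the real and imaginary parts, and conclude that $\xi$ is admissible.

Now let $\eta$ be admissible, with slope zero in the first case. Since $(\cL+\ri\omega)\partial F=A\partial F-\partial X$, the drift of $\Gamma\cdot\overline\eta$ is $\Gamma\cdot(\dot{\overline\eta}+A\overline\eta)-e^{\ri\omega t}\partial X\cdot\overline\eta$. Thus the drift of $A[\xi,\overline\eta]-\Gamma\cdot\overline\eta$ is
\begin{align*}
e^{\ri\omega t}\partial X\cdot\overline\eta+N\sigma_N''ss_\eta-\sum_{j=1}^N\langle\cD\xi,\cD\eta\rangle(j,t),
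\end{align*}
which is integrable. By \eqref{e:Abounds} and the first part of Lemma \ref{l:hardy}, the local martingale part is a martingale. Taking expectations proves the second identity in \eqref{e:response}. Applied to the periodization of $\eta$, it proves \eqref{e:local} after unfolding the sum. The same argument for $A[\xi,\overline\xi]$ gives the first identity in \eqref{e:response}.
\end{proof}

The second case shows that $\sigma_N$ is convex. For $p\ne0$, let $X_p=\sum_{j=1}^Ne^{\ri pj}\phi_j$, so that $\partial_jX_p=e^{\ri pj}$. The spectral theorem for $-\cL$ gives a measure $\nu_p$ on $(0,\infty)$ such that
\begin{align*}
S_p(t):=\frac1N\bE\big[X_p(t)\overline{X_p(0)}\big]=\int\frac{e^{-\lambda|t|}}{2\lambda}\nu_p(\rd\lambda).
\end{align*}
Its mass is $N^{-1}\bE|\partial X_p|^2=1$. If $\xi$ is the response to $X=X_p$, then \eqref{e:response} reads
\begin{align}\label{e:G}
\cE(\xi,\xi)=\bE\xi_0(0)=G(p,\omega):=\int\frac{\nu_p(\rd\lambda)}{\lambda^2+\omega^2},\qquad\cE(\xi,\eta)=\bE\overline{\eta_0(0)}.
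\end{align}
For $t\ge0$, the variable $Y_j(t)=x_j(t)-x_0(0)-j\ell$ is centered, and Fourier inversion gives
\begin{align}\label{e:Y}
\bE Y_j(t)^2=\frac tN+\frac2N\sum_{p\ne0}\big(S_p(0)-\cos(pj)S_p(t)\big).
\end{align}

\begin{lem}\label{l:rigid}
All moments of $g_0$ are bounded along the sequence, and
\begin{gather*}
G(p,\omega)\le\frac C{p^2+\omega^2},\qquad\bE Y_j(t)^2\le\frac tN+C\log(2+|j|+t),\qquad\|Y_j(0)\|_6^2\le C\log(2+|j|),\\
\bP(d_r<r\ell_*/2)\le Ce^{-c\sqrt r},\qquad\bigg\|\frac1T\int_0^Tg_0(t)\rd t-\ell\bigg\|_2^2\le\frac CT.
\end{gather*}
\end{lem}

\begin{proof}
Linear functions of the gaps are log-concave random variables, by Lemma \ref{l:reg}(2). Such a variable has exponential tails on the scale of its standard deviation, and its $L^a$ norm is at most $C_a$ times its $L^1$ norm. As $\bE g_0=\ell$, the moments of $g_0$ are bounded, and so is $\bE\alpha(g_0)^{-2}$.

The field in \eqref{e:G} has $\bE\nabla\xi_0(0)=(e^{\ri p}-1)G$ and $\bE\dot\xi_0(0)=\ri\omega G$. By Cauchy--Schwarz and \eqref{e:hardy}, $(p^2+\omega^2)G^2\le CG$. It follows that $S_p(0)\le G(p,0)^{1/2}\le C/|p|$. Also $S_p(0)-S_p(t)\le t/2$. So the summand in \eqref{e:Y} is at most $C\min\{|j|+t,1/|p|\}$, which gives the second bound. The third and fourth follow by log-concavity. The last left side is at most $(TN)^{-1}\sum_{p\ne0}|e^{\ri p}-1|^2G(p,0)$.
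\end{proof}

\subsection{The Thermodynamic Limit}

A \emph{control} is a pair of square integrable families $(g_j(t),u_j(t))$, stationary for the shifts of $\bZ\times\bR$, such that $g_j\ge0$, $\bE g_0=\ell_*$ and
\begin{align}\label{e:control}
\rd g_j=(u_{j+1}-u_j)\rd t+\rd B_{j+1}-\rd B_j.
\end{align}
Its \emph{cost} is $\bE[u_0^2/2+\sum_{r\ge1}v(g_0+\dots+g_{r-1})]$. Let $\sigma(\ell_*)$ be the infimum of the cost.

\begin{prop}\label{p:limit}
There is a control $(g^*,u^*)$, depending only on $v$ and $\ell_*$, with the following properties. Along every approximating sequence, $\sigma_N(\ell)\to\sigma(\ell_*)$, the potential energy $\bE\sum_rw(d_r)$ converges to $\bE\sum_rv(d_r^*)$, and $\sup_{|t|\le T}|g_j(t)-g_j^*(t)|\to0$ in $L^2$ for all $j$ and $T$. Almost surely, the $g_j^*$ never vanish.
\end{prop}

\begin{proof}
Placing the particles in disjoint intervals shows that $\sigma_N$ is locally bounded, uniformly along the sequence. These functions are convex and nonnegative, hence locally equi-Lipschitz.

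We first show that $\limsup\sigma_N(\ell)$ is at most the cost of any control. We use the following result of \cite{BR}. If a probability measure $\mu$ on $\bR^d$ and a vector field $\mathbf u\in L^2(\mu)$ satisfy $\int(\frac12\Delta f+\mathbf u\cdot\partial f)\rd\mu=0$ for all $f\in C_c^\infty$, then $\mu=\varpi^2\rd x$ with $\varpi\in H^1(\bR^d)$ and $\int|\partial\varpi|^2\le\int|\mathbf u|^2\rd\mu$. By It\^o's formula and stationarity, this applies to the relative positions of $M$ consecutive particles of the control, with $\mathbf u$ the conditional expectation of their drift. So the square root of their density has kinetic energy at most $M\bE u_0^2/2$.

Split $N$ particles into independent blocks with this law and fewer than $M$ single particles. Separate these by independent gaps, whose density has a fixed smooth square root translated to $[\delta M,\delta M+1]$. The square root of the joint density of the $N$ gaps is in $H^1(\bR^N)$ and vanishes outside the orthant. The cross terms in its kinetic energy vanish, since it is a product of real functions. The interaction between blocks contributes at most $M\sum_{i\ge1}v(i\delta M)$ per particle. Its energy per particle therefore exceeds the cost by at most $C/M+C_\delta M^{1-\sfs}+o(1)$. On the other hand, the $\partial_j$ preserve the total length. Conditioning on the length and using Jensen's inequality, this energy per particle is at least $\sigma_N(\ell')$, where $|\ell'-\ell_*|\le\delta+C/M+o(1)$. Letting $N\to\infty$, then $M\to\infty$, and then $\delta\to0$ proves the claim.

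Next, $\sigma_N(\ell)=\bE[u_0^2/2+\sum_rw(d_r)]$. Take a weak $L^2$ limit of $(g_0(0),u_0(0))$ along a subsequence. On functions of finitely many $B_i$, a cyclic shift agrees with the ordinary shift once $N$ is large. So the translates converge weakly to the translates of the limit, which is therefore a control. By convexity and the monotone convergence $v_\eps\uparrow v$, the kinetic and potential parts of the cost are both lower semicontinuous. Hence the limit is a minimizer, $\sigma_N(\ell)\to\sigma(\ell_*)$, and both parts converge. In particular, $u_j$ converges strongly. By strict convexity, all minimizers have the same drift $u^*$.

By \eqref{e:control}, the increments of $g_j$ converge in $L^2$, locally uniformly. By the last bound of Lemma \ref{l:rigid}, $g_j(0)$ is within $CT^{-1/2}$ of $\ell-T^{-1}\int_0^T(g_j(t)-g_j(0))\rd t$ in $L^2$. So $g_j(0)$ converges strongly, to a limit determined by $u^*$.

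Finally, an It\^o process with constant diffusion coefficient and square integrable drift has a law that is absolutely continuous with respect to Brownian motion \cite[Theorem 7.4]{LS}. A Brownian path that reaches zero becomes negative at once. As $g_j^*\ge0$, it never reaches zero.
\end{proof}

Taking $\eps\to0$ fast enough shows that $\sigma$ is also the limiting energy per particle for the potential $v$.

\section{Sound Waves and the Fermi Surface}\label{s:proof}

The theorems follow from three propositions. The first is used in the proofs of the other two.

\begin{prop}\label{p:mode}
The function $\sigma$ is $C^2$, and $\sigma''>0$. Along every approximating sequence, $\sigma_N''(\ell)\to\sigma''(\ell_*)$. If $p\ne0$ and $(p,\omega)\to0$ along the sequence, then $(\sigma''(\ell_*)p^2+\omega^2)G(p,\omega)\to1$.
\end{prop}

\begin{prop}\label{p:flat}
Consider an approximating sequence with $\ell=1/\rho$. Let $R\to\infty$ with $R/N\to0$, and let $k_N\in(2\pi/L)\bZ$ converge to $k$. Suppose that, vaguely,
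\begin{align}\label{e:blowup}
\frac{2\pi R}L\sum_{k'}n_N(k')\delta_{R(k'-k_N)}\to\fn(q)\rd q.
\end{align}
If $|k|\ne\sfc$ or $\sfc>\pi\rho$, then $\fn$ is constant.
\end{prop}

\begin{prop}\label{p:speed}
If \eqref{e:steep} holds, then $\sfc>\pi\rho$ for every $\rho>0$.
\end{prop}

\begin{proof}[Proof of Theorems \ref{t:main} and \ref{t:general}]
If \eqref{e:nojump} fails, there is a sequence with $\delta\to0$, $N\delta\to\infty$ and $k_N\to k\in\cK$, along which $|Z_N(k_N,\delta)|$ stays bounded away from zero. This remains so after rounding $k_N$ to $(2\pi/L)\bZ$, and after replacing $v$ by $v_\eps$ with $\eps\to0$ fast enough. Let $R=1/\delta$. Since $0\le n_N\le1$, the convergence \eqref{e:blowup} holds along a subsequence, with $0\le\fn\le1$. Then $\int_{-1}^0\fn\ne\int_0^1\fn$. Under the hypotheses of Theorem \ref{t:general}, this contradicts Proposition \ref{p:flat}. Theorem \ref{t:main} follows by Proposition \ref{p:speed}.
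\end{proof}

\subsection{Cutoffs near Collisions}

The differences of an admissible field must be small across small gaps. To build such fields, for $\kappa,\delta>0$ and $m$ from \eqref{e:wbounds}, define
\begin{align*}
\theta_j(t)=\int_0^\infty\exp\Big(-z-\kappa\int_{t-z}^t(g_j^{-2}-\delta^{-2})_+\rd t'\Big)\rd z\in(0,1],\qquad\vartheta_j=\theta_j^m.
\end{align*}
These are stationary, and $\dot\theta_j=1-\theta_j-\kappa(g_j^{-2}-\delta^{-2})_+\theta_j$. Hence
\begin{align}\label{e:thetadot}
|\dot\vartheta_j|\le m\big(1-\theta_j+\kappa\vartheta_jg_j^{-2}\mathbf 1_{g_j<\delta}\big).
\end{align}
A star will denote the same construction with $g^*$ in place of $g$. For starred fields, $\cD,\cE,\cQ$ are defined with $g^*$ and $v$. By Proposition \ref{p:limit}, $\vartheta_j(t)$ and $\dot\vartheta_j(t)$ converge in probability to their starred versions.

\begin{lem}\label{l:cutoff}
There is a choice of $\kappa$, depending only on $m$, such that for every $\delta>0$ and $0\le l<r$,
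\begin{align*}
\|\vartheta_0g_0^{-2}\|_{32}+\|\dot\vartheta_0\|_{32}\le C_\delta,\qquad\|\vartheta_lw''(d_r)^{1/2}\|_8\le C_\delta r^{-1-\sfs/2}.
\end{align*}
\end{lem}

\begin{lem}\label{l:y}
There are real admissible fields $y$, of type $(0,0)$ and slope one, which are increasing in $j$ and satisfy
\begin{align}\label{e:ybounds}
\|y_0\|_4+\|g_0^{-2}\nabla y_0\|_4\le C,\qquad\|\cD_ry\|_4\le C(1+r)^{-\sfs/2}.
\end{align}
There is a field $y^*$, increasing in $j$, with $y_j^*-j$ stationary and with the same bounds, such that $y_j(t)\to y_j^*(t)$ and $\cD_ry(j,t)\to\cD_ry^*(j,t)$ in $L^2$.
\end{lem}

\begin{proof}[Proof of Lemma \ref{l:cutoff}]
Let $a=32m$. We claim that $\bE(\theta_0/g_0)^a\le C_\delta$. Let $\gamma=2^{-i}$ with $i\ge1$, and write $Z_z=g_0(-z)-g_0(0)$. Put
\begin{align*}
\Lambda=\int_{\gamma^2}^{\gamma^{3/2}}\frac{\rd z}z=\frac12\log\frac1\gamma,\qquad I=\int_{\gamma^2}^{\gamma^{3/2}}\frac{Z_z^2}{z^2}\rd z.
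\end{align*}
If $g_0(0)\le\gamma$, then $g_0(-z)^2\le2(z+Z_z^2)$ for $z\ge\gamma^2$. By Cauchy--Schwarz, on this event,
\begin{align*}
\theta_0(0)\le\gamma^{3/2}+\exp\bigg(\frac\kappa{\delta^2}-\frac\kappa2\,\frac{\Lambda^2}{\Lambda+I}\bigg).
\end{align*}
For a standard Brownian motion in place of $Z$, we have $\bE I=\Lambda$, and $\sqrt I$ is $2$-Lipschitz in the Cameron--Martin norm by the classical Hardy inequality. Gaussian concentration and the Lyons--Zheng decomposition thus give $\bP(I>C_a\Lambda)\le2\gamma^{a+1}$. Take $\kappa=6(1+C_a)$. Then $\theta_0(0)\le C_\delta\gamma^{3/2}$ when $g_0(0)\le\gamma$ and $I\le C_a\Lambda$. Summing over the events $\{\gamma/2<g_0(0)\le\gamma\}$ proves the claim.

The claim and \eqref{e:thetadot} give the first estimate. For the second, $w''(d_r)\le Cr^{-2-\sfs}$ if $d_r\ge r\ell_*/2$. On the complement we use $w''(d_r)\le C(1+g_l^{-2m})$, the claim, H\"older's inequality and Lemma \ref{l:rigid}.
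\end{proof}

\begin{proof}[Proof of Lemma \ref{l:y}]
Take $\delta=\ell_*/4$, and define
\begin{align*}
D_i=\sum_{l\ge i}\frac{\vartheta_l}{(1+l-i)^3},\qquad y_j=j-\sum_{i<j\le l}\frac{\vartheta_l}{D_i(1+l-i)^3}.
\end{align*}
Then
\begin{align*}
\nabla y_j=\vartheta_j\sum_{i\le j}\frac1{D_i(1+j-i)^3}>0.
\end{align*}
We use Lemma \ref{l:rigid} and the Lyons--Zheng decomposition. With probability $1-Ce^{-c\sqrt r}$, one of the gaps $g_0,\dots,g_{r-1}$ is at least $\ell_*/2$ at time zero, and none of them deviates from its value at time zero by more than $\ell_*/4$ on $[-1/r,0]$. Then one of $\theta_0,\dots,\theta_{r-1}$ is at least $1/(2r)$, so $D_0\ge r^{-3}(2r)^{-m}$. Hence all moments of $1/D_0$ are bounded. The estimates \eqref{e:ybounds} now follow from H\"older's inequality and Lemma \ref{l:cutoff}, on writing $y_r-y_0=\sum_{l=0}^{r-1}\nabla y_l$. The series converge uniformly in $L^4$, as do their time derivatives, and their terms converge in probability. Together with \eqref{e:ybounds}, this gives the convergence to $y^*$.
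\end{proof}

\subsection{Proof of Proposition \ref{p:mode}}

Let $\cW$ be the space of fields $\chi$ on $\bZ\times[0,\infty)$, over the limiting system, such that $(\nabla\chi_j,\dot\chi_j)$ is stationary and
\begin{align*}
\cE(\chi,\chi)+\bE\big[\fh(g_0^*)|\nabla\chi_0|^2\big]<\infty.
\end{align*}
Since $\bE\fh(g_0^*)^{-1}<\infty$, the \emph{mean gradient} $(\bE\nabla\chi_0,\bE\dot\chi_0)$ is defined. The fields $y^*$ and $t$ belong to $\cW$, with mean gradients $(1,0)$ and $(0,1)$. Put
\begin{align}\label{e:abar}
\mathfrak a=\inf\big\{\cE(\chi,\chi):\chi\in\cW\text{ has mean gradient }(1,0)\big\}.
\end{align}
The infimum for a real mean gradient $(e_1,e_2)$ is then $\mathfrak ae_1^2+e_2^2$.

We treat the two limits in the proposition together. In the first case, let $\xi$ be the response to $X_p$, put $\varrho=(p^2+\omega^2)^{1/2}$, and pass to a subsequence along which $(p,\omega)/\varrho\to(e_1,e_2)$. Set
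\begin{align*}
\widetilde\xi=\frac\xi{\ri\varrho G(p,\omega)},\qquad\widetilde y_j=\frac{e^{\ri(py_j+\omega t)}}{\ri\varrho},\qquad\mathfrak e=\frac1{\varrho^2G(p,\omega)}.
\end{align*}
In the second case, let $\widetilde\xi$ be the response of slope one, and set $\widetilde y=y$, $\mathfrak e=\sigma_N''(\ell)$ and $(e_1,e_2)=(1,0)$. In both cases $\widetilde y$ is admissible, and \eqref{e:response} and \eqref{e:G} give
\begin{align}\label{e:energy}
\cE(\widetilde\xi,\widetilde\xi)=\mathfrak e,\qquad\cE(\widetilde\xi,\widetilde y)=(1+o(1))\mathfrak e.
\end{align}
By Lemma \ref{l:y} and $\sfs>1$, we have $\cD\widetilde y(0,0)\to\cD(e_1y^*+e_2t)(0,0)$ in $L^2(\bP;\ell^2)$. So $\mathfrak e\le C$ by Cauchy--Schwarz.

By \eqref{e:hardy} and H\"older's inequality, $\nabla\widetilde\xi_j$ is bounded in $L^{3/2}$. The time derivative is bounded in $L^2$. Along a subsequence they converge weakly. The limits are stationary, because the phases $e^{\ri(pj+\omega t)}$ tend to one. They are the differences and the time derivative of a field $\xi^*$, which has mean gradient $(e_1,e_2)$. The weights $w''(x_{j+r}-x_j)$ converge in probability, so Egorov's theorem identifies $\cD\xi^*$ as the weak $L^2$ limit of $\cD\widetilde\xi$. The same reasoning, with \eqref{e:hardy} and the last part of Lemma \ref{l:pair}, gives $\bE\fh(g_0^*)|\nabla\xi_0^*|^2\le C$. Thus $\xi^*\in\cW$, and by \eqref{e:energy},
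\begin{align}\label{e:elimit}
\mathfrak e\to\cE(\xi^*,e_1y^*+e_2t).
\end{align}

\begin{lem}\label{l:harmonic}
If $\chi\in\cW$ has mean gradient zero, then $\cE(\xi^*,\chi)=0$.
\end{lem}

\begin{proof}[Proof of Proposition \ref{p:mode}]
By Lemma \ref{l:harmonic}, the limit in \eqref{e:elimit} equals $\cE(\xi^*,\xi^*)$, and $\xi^*$ minimizes $\cE$ among the fields in $\cW$ with its mean gradient. So $\mathfrak e\to\mathfrak ae_1^2+e_2^2$. As the subsequence was arbitrary, $\sigma_N''(\ell)\to\mathfrak a$ and $(\mathfrak ap^2+\omega^2)G(p,\omega)\to1$. Here $\mathfrak a>0$, because $\mathfrak e\ge c$ in the first case by Lemma \ref{l:rigid}. The number $\mathfrak a$ depends only on $v$ and $\ell_*$, and the convergence holds whenever $\ell\to\ell_*$. Hence $\sigma_N''$ converges locally uniformly, which shows that $\sigma\in C^2$ and $\sigma''(\ell_*)=\mathfrak a$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{l:harmonic}]
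We first claim that $\cQ(\xi^*,\eta)=0$ for every bounded real field $\eta$, supported in a deterministic compact subset of $\bZ\times(0,\infty)$, such that
\begin{align}\label{e:finite}
\cQ(\eta,\eta)+\bE\int\sum_j\fh(g_j^*)|\nabla\eta_j|^2\rd t<\infty.
\end{align}
We may assume $\eta\ge0$. Then $\eta=\sum_S\zeta_S\mathbf 1_S$, where $S$ runs over finitely many finite subsets of $\bZ$ and $\zeta_S=(\min_S\eta-\max_{S^c}\eta)_+$. Since $\zeta_S\le|\eta_i-\eta_j|$ for $i\in S$ and $j\notin S$, each summand satisfies \eqref{e:finite}. So we may take $\eta=\zeta\mathbf 1_S$.

Let $\vartheta_S$ be the product of the $\vartheta_l$ over those $l$ for which exactly one of $l,l+1$ lies in $S$. By Lemma \ref{l:cutoff}, we can use $\zeta\vartheta_S\mathbf 1_S$ in \eqref{e:local}. This is legitimate because all systems share the filtration $\cF_t$. We find that $\cQ(\widetilde\xi,\zeta\vartheta_S\mathbf 1_S)$ is $O(\varrho\mathfrak e)=o(1)$ in the first case, and zero in the second. For each $r$, at most $2|S|$ indices $j$ contribute. So Lemma \ref{l:cutoff} gives strong convergence of the test field, with uniformly small tails in $r$. Therefore $\cQ(\xi^*,\zeta\vartheta_S^*\mathbf 1_S)=0$.

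Now let $\delta\to0$. Since the $g_l^*$ never vanish, $\theta_l^*\to1$. By \eqref{e:thetadot} and \eqref{e:finite}, $\zeta\dot\vartheta_S^*\to0$ in $L^2(\rd t\,\rd\bP)$. The claim follows by dominated convergence.

We may assume that $\chi$ is real and $\chi_0(0)=0$. Fix $\gamma>0$ and a nonzero $\beta\in C_c^\infty(0,1)$ with $0\le\beta\le1$. For a large integer $K$, let $\chi^K$ be the truncation of $\chi$ to $[-\gamma K,\gamma K]$, and let
\begin{align*}
\Theta_j(t)=\beta(t/K)\min\big\{1,(y_j^*-y_0^*)_+/K,(y_K^*-y_j^*)_+/K\big\}.
\end{align*}
As $y^*$ is increasing, $\Theta_j=0$ unless $0<j<K$. Also $|\Theta_i-\Theta_j|\le|y_i^*-y_j^*|/K$ and $\|\dot\Theta_j\|_2\le C/K$. So the claim applies to $\Theta\chi^K$. By Cauchy--Schwarz, the terms in which a derivative or a difference falls on $\Theta$ contribute $O(\gamma K^2)$. Hence
\begin{align}\label{e:box}
K^{-2}\,\bE\int\sum_j\Theta_j\langle\cD\xi^*,\cD\chi^K\rangle(j,t)\rd t=O(\gamma).
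\end{align}
The shifts in $j$ and in $t$ are each ergodic. Writing $\chi_j(t)=\int_0^t\dot\chi_0+\sum_{l=0}^{j-1}\nabla\chi_l(t)$, the ergodic theorem gives $\|\chi_j(t)\|_1=o(K)$, uniformly for $0\le j,t\le2K$. For each $r$, it follows that $\cD_r\chi^K=\cD_r\chi$ with probability tending to one. Moreover $|\cD_r\chi^K|\le|\cD_r\chi|$, and $\Theta_j(t)-\beta(t/K)\min\{j/K,1-j/K\}\to0$ in probability, uniformly for $0\le j\le K$. By stationarity and dominated convergence, the left side of \eqref{e:box} tends to $\frac14\cE(\xi^*,\chi)\int\beta$. Letting $\gamma\to0$ ends the proof.
\end{proof}

\subsection{Density and Current Fluctuations}

In this subsection and the next we are in the setting of Proposition \ref{p:flat}. For a Schwartz function $f$, let $f_R(x)=\sum_{i\in\bZ}f((x+iL)/R)$. On the Fock space of the circle, define the density and current operators by the sums over particles
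\begin{align*}
\sfD(f)=\sum_jf_R(x_j),\qquad\sfJ(f)=-\ri\sum_j\Big(f_R(x_j)\partial_j+\frac12(f_R)'(x_j)\Big).
\end{align*}
Let $\mathscr S$ be the space of real $f$ with $\widehat f\in C_c^\infty(\bR\setminus\{0\})$. For $f\in\mathscr S$, let $\widetilde f\in\mathscr S$ have Fourier transform $\ri\sgn(q)\widehat f(q)/(2\sfc)$. We equip $\mathscr S$ with the inner product
\begin{align*}
\langle f,f_1\rangle_{\mathscr S}=\frac\rho{4\pi\sfc}\int|q|\overline{\widehat f(q)}\widehat f_1(q)\rd q=\rho\int\widetilde ff_1'\rd x.
\end{align*}

\begin{lem}\label{l:annihilate}
For $f,f_1\in\mathscr S$, we have
\begin{align*}
\big\|\big(\sfD(f)+2\ri\sfJ(\widetilde f)\big)\Psi\big\|\to0,\qquad\big\|\big(\ri[\sfJ(\widetilde f),\sfD(f_1)]-\langle f,f_1\rangle_{\mathscr S}\big)\Psi\big\|\to0.
\end{align*}
\end{lem}

\begin{proof}
Let $\mathsf H=R(H-N\sigma_N(\ell))\ge0$. For a real Schwartz function $f$, define $P$ by $\widehat P=|\widehat f|^2$. Conjugated by $\Psi$, the semigroup of $\mathsf H$ is that of \eqref{e:SDE}, sped up by $R$. Averaging over the uniform rotation of the circle gives
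\begin{align}\label{e:twotime}
\langle\sfD(f)\Psi,e^{-t\mathsf H}\sfD(f)\Psi\rangle=\rho R\sum_{j\in\bZ}\bE P\Big(\frac{j\ell+Y_j(Rt)}R\Big).
\end{align}
At $t=0$, Lemma \ref{l:rigid} shows that this is $(\rho R\int f)^2+o(R^2)$. The mean of $\sfD(f)$ is $\rho R\int f$, so $\|(R^{-1}\sfD(f)-\rho\int f)\Psi\|\to0$. The commutator $\ri[\sfJ(\widetilde f),\sfD(f_1)]$ is multiplication by $\sum_j\widetilde f_R(x_j)(f_{1,R})'(x_j)$. This differs from $R^{-1}\sfD(\widetilde ff_1')$ by $o(1)$ uniformly, since $L/R\to\infty$ and the functions decay rapidly. The second statement follows.

Now let $f\in\mathscr S$, fix $t\ge0$, and expand $P$ in \eqref{e:twotime} to second order around $j\ell/R$. For $Y=Y_j(Rt)$, Lemma \ref{l:rigid} and the Lyons--Zheng bound give $\bE Y^6\le CR^3\log^3(R+|j|)$ and
\begin{align*}
\bE|Y|^3\le(\bE Y^2)^{3/4}(\bE Y^6)^{1/4}\le CR^{3/4}\log^2(R+|j|).
\end{align*}
So the remainder is at most $CR^{-2}\sum_j(1+|j|/R)^{-3}\bE[|Y|^3+R^{-3}Y^6]=o(1)$. The first order term vanishes. For large $R$, Poisson summation gives $\sum_jP(j\ell/R)=\sum_jP''(j\ell/R)=0$. By \eqref{e:Y} and Poisson summation again, \eqref{e:twotime} equals
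\begin{align*}
\frac{\rho^2}N\sum_{p\ne0}q^2|\widehat f(q)|^2S_p(Rt)+o(1),\qquad\text{where }q=pR/\ell.
\end{align*}
Apply Proposition \ref{p:mode} with $\omega$ an arbitrary fixed multiple of $p$. It gives convergence of the Stieltjes transform of the law of $\lambda^2/p^2$ under $\nu_p$. So the law of $\lambda/|p|$ converges to the point mass at $\sfc/\ell$, along any sequence $p\to0$. As $p^2G(p,0)\le C$, the variable $|p|/\lambda$ is uniformly integrable. Hence $S_p(Rt)=(1+o(1))Re^{-\sfc|q|t}/(2\sfc|q|)$, uniformly on the support of $\widehat f$, and
\begin{align}\label{e:laplace}
\langle\sfD(f)\Psi,e^{-t\mathsf H}\sfD(f)\Psi\rangle\to\frac\rho{4\pi\sfc}\int|q||\widehat f(q)|^2e^{-\sfc|q|t}\rd q.
\end{align}

Thus the spectral measures of $\mathsf H$ in the vectors $\sfD(f)\Psi$ converge weakly. We next bound their third moments, by a form of the third moment sum rule \cite{Puf}. We have $\mathsf H\sfD(f)\Psi=-\ri\sfJ(f')\Psi$. Put $h=(f')_R$, and let $\Psi_z$ be the unitary transport of $\Psi$ by the diffeomorphism $T(x)=x+zh(x)$. Then $\Psi_z=\Psi-\ri z\sfJ(f')\Psi+o(z)$, and the energy of $\Psi_z$ is
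\begin{align*}
\bE\sum_{j=1}^N\bigg[\frac12\Big(\frac{u_j}{T'(x_j)}-\frac{T''(x_j)}{2T'(x_j)^2}\Big)^2+\sum_{r\ge1}w\big(T(x_{j+r})-T(x_j)\big)\bigg].
\end{align*}
This is smooth in $z$ and minimal at $z=0$. After averaging over rotations, its second derivative there is at most
\begin{align*}
C\int_0^L(h'^2+h''^2)\rd x\cdot\bE\Big[1+u_0^2+\sum_rd_r^2w''(d_r)\Big]\le\frac CR,
\end{align*}
by \eqref{e:wbounds} and Lemma \ref{l:rigid}. Apply lower semicontinuity of the form of $\mathsf H$ to $(\Psi_z-\Psi)/z$. This gives $\langle\sfJ(f')\Psi,\mathsf H\sfJ(f')\Psi\rangle\le C$, which is the required bound.

So the second moments converge, that is, $\|\sfJ(f')\Psi\|^2\to\sfc^2\langle f',f'\rangle_{\mathscr S}$. Every element of $\mathscr S$ is the derivative of another, and hence $4\|\sfJ(\widetilde f)\Psi\|^2\to\langle f,f\rangle_{\mathscr S}$. By \eqref{e:laplace}, $\|\sfD(f)\Psi\|^2$ has the same limit. The first statement now follows from the second and the identity
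\begin{align*}
\|(\sfD+2\ri\sfJ)\Psi\|^2=\|\sfD\Psi\|^2+4\|\sfJ\Psi\|^2-2\langle\Psi,\ri[\sfJ,\sfD]\Psi\rangle.&\qedhere
\end{align*}
\end{proof}

\subsection{Proof of Proposition \ref{p:flat}}

Let $\cG(z)=(2\pi)^{-1}\int\fn(q)e^{\ri qz}\rd q$, a tempered distribution. Set
\begin{align*}
\cG^+=\delta_0-\cG,\qquad\cG^-(z)=\cG(-z),\qquad a_1=\frac{(\sfc-k)^2}{4\pi\rho\sfc},\qquad a_2=\frac{(\sfc+k)^2}{4\pi\rho\sfc}.
\end{align*}

\begin{lem}\label{l:positive}
For $0\le\gamma_1\le a_1$, $0\le\gamma_2\le a_2$ and $\delta>0$, both of the distributions $(\delta+\ri z)^{\gamma_1}(\delta-\ri z)^{\gamma_2}\cG^\pm(z)$ are positive definite.
\end{lem}

\begin{proof}[Proof of Proposition \ref{p:flat}]
Since $\fn$ is bounded, $\cG^\pm$ acts continuously on functions with integrable Fourier transform, and hence on $W^{1,a}(\bR)$ for $1<a\le2$. If $\gamma_1+\gamma_2>0$, the multipliers in Lemma \ref{l:positive} converge as $\delta\to0$, locally in $W^{1,a}$, for some $a>1$. So we may take $\delta=0$.

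If $|k|\ne\sfc$, choose $\gamma_1=\gamma_2=\gamma>0$. Then $|z|^{2\gamma}\cG(-z)$ and $-|z|^{2\gamma}\cG(z)$ are positive definite. Reflection preserves positive definiteness, so $|z|^{2\gamma}\cG=0$. Thus $\cG$ is supported at the origin, and the bounded function $\fn$ is constant.

Suppose that $k=\sfc>\pi\rho$; the case $k=-\sfc$ is symmetric. Then $a_2=\sfc/(\pi\rho)>1$. Taking $(\gamma_1,\gamma_2)=(0,1)$ shows that $-\ri z\cG^-$ is positive definite, which means that $\fn$ is monotone. Its derivative is then a finite measure, so $z\cG^-$ is a continuous function. Taking $(\gamma_1,\gamma_2)=(0,a_2)$, we see that $(-\ri z)^{a_2}\cG^-$ is a continuous positive definite function which vanishes at the origin. It therefore vanishes identically, and again $\fn$ is constant.
\end{proof}

\begin{proof}[Proof of Lemma \ref{l:positive}]
For $h\in C_c^\infty(\bR)$, define the particle and hole vectors
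\begin{align*}
\Phi^+(h)=a^*\big(R^{-1/2}e^{\ri k_Nx}h_R\big)\Psi,\qquad\Phi^-(h)=a\big(R^{-1/2}e^{\ri k_Nx}\overline{h_R}\big)\Psi.
\end{align*}
They are linear in $h$ and belong to $H^1$. For large $N$, the operators applied to $\Psi$ have norm $\|h\|_{L^2}$. With inner products antilinear in the first argument, \eqref{e:blowup} gives
\begin{align}\label{e:gram}
\langle\Phi^\pm(h),\Phi^\pm(h_1)\rangle\to\iint\cG^\pm(x-y)\overline{h(x)}h_1(y)\rd x\rd y.
\end{align}
Fix a sign and write $\Phi=\Phi^\pm$.

Let $f_1,\dots,f_d$ be orthonormal in $\mathscr S$. Put $\sfD_l=\sfD(f_l)$, $\sfJ_l=\sfJ(\widetilde f_l)$, $\sfA_l=\sfD_l+2\ri\sfJ_l$ and $\mu_l=\pm(f_l+2\ri k\widetilde f_l)$. The second quantization $\mathsf O$ of a symmetric one-particle operator $O$ satisfies $[\mathsf O,a^*(\varphi)]=a^*(O\varphi)$ and $[\mathsf O,a(\varphi)]=-a(O\varphi)$. On our wave packets, $-\ri\partial$ acts as multiplication by $k$, up to $o(1)$. Since the creation and annihilation operators are bounded, Lemma \ref{l:annihilate} yields, in norm,
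\begin{align}\label{e:coherent}
\sfA_l\Phi(h)=\Phi(\mu_lh)+o(1),\qquad\ri[\sfJ_l,\sfD_{l'}]\Phi(h)=\delta_{ll'}\Phi(h)+o(1).
\end{align}
The errors are uniform over $h$ with fixed support and bounded $C^1$ norm.

For $t\in\bR^d$, let $E_t=\exp(\ri\sum_lt_l\sfD_l)$ and $\Xi_t(h,h_1)=\langle\Phi(h),E_t\Phi(h_1)\rangle$. As $E_t$ is a unitary multiplication operator and $\sfJ_l$ is of first order,
\begin{align*}
(\sfD_l-2\ri\sfJ_l)E_t+E_t\sfA_l=2\sfD_lE_t-2\ri E_t\sum_{l'}t_{l'}\,\ri[\sfJ_l,\sfD_{l'}].
\end{align*}
Together with \eqref{e:coherent}, this gives
\begin{align*}
\partial_{t_l}\Xi_t(h,h_1)=-t_l\Xi_t(h,h_1)+\frac\ri2\big(\Xi_t(\mu_lh,h_1)+\Xi_t(h,\mu_lh_1)\big)+o(1).
\end{align*}
Write $t\cdot\mu=\sum_lt_l\mu_l$. For fixed $t$, it follows that the function
\begin{align*}
\tau\mapsto e^{\tau^2|t|^2/2}\,\Xi_{\tau t}\big(e^{-\ri(1-\tau)t\cdot\mu/2}h,\ e^{\ri(1-\tau)t\cdot\mu/2}h\big)
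\end{align*}
has derivative $o(1)$, uniformly on $[0,1]$. Comparing its endpoints and using \eqref{e:gram},
\begin{align*}
\Xi_t(h,h)\to e^{-|t|^2/2}\iint\cG^\pm(x-y)\overline{h(x)}h(y)\exp\Big(\frac\ri2t\cdot\big(\overline{\mu(x)}+\mu(y)\big)\Big)\rd x\rd y.
\end{align*}
The $\sfD_l$ commute, so the left side is a positive definite function of $t$. The limit is continuous and integrable, and therefore its integral over $\bR^d$ is nonnegative. The Gaussian integral produces the factor $\exp(-\frac18\sum_l(\overline{\mu_l(x)}+\mu_l(y))^2)$. Replacing $h$ by $h\exp(\frac18\sum_l\mu_l^2)$, we obtain
\begin{align}\label{e:pos}
\iint\cG^\pm(x-y)\overline{h(x)}h(y)\exp\Big(-\frac14\sum_l\overline{\mu_l(x)}\mu_l(y)\Big)\rd x\rd y\ge0.
\end{align}

Now let $(f_l)$ run through an orthonormal basis of the functions in $\mathscr S$ with Fourier support in $\{1/M<|q|<M\}$. Since $\widehat\mu_l=\pm(1-k\sgn(q)/\sfc)\widehat f_l$, Parseval's identity gives, with $z=x-y$,
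\begin{align*}
\frac14\sum_{l=1}^\infty\overline{\mu_l(x)}\mu_l(y)=\int_{1/M}^M\big(a_1e^{-\ri qz}+a_2e^{\ri qz}\big)\frac{\rd q}q.
\end{align*}
By Dini's theorem on the diagonal and Cauchy--Schwarz, the series and its derivatives converge locally uniformly. So \eqref{e:pos} holds for the full series.

Multiplication by the Fourier transform of a compactly supported positive measure preserves positive definiteness, and so does multiplication by its exponential. We may therefore replace $a_i$ by $\gamma_ie^{-\delta q}$ in the last integral. After multiplying by a positive constant, we find that
\begin{align*}
\cG^\pm(z)\exp\bigg(\int_{1/M}^M\big(\gamma_1(1-e^{-\ri qz})+\gamma_2(1-e^{\ri qz})\big)e^{-\delta q}\frac{\rd q}q\bigg)
\end{align*}
is positive definite. As $M\to\infty$, the exponential converges to $(1+\ri z/\delta)^{\gamma_1}(1-\ri z/\delta)^{\gamma_2}$, locally uniformly with all derivatives.
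\end{proof}

\subsection{Lower Bound on the Sound Velocity}

\begin{proof}[Proof of Proposition \ref{p:speed}]
Take an approximating sequence with $\ell=1/\rho$. By scaling, $N\tau^2\sigma_N(\tau\ell)$ is the ground state energy on $\Sigma$ for the pair potential $\tau^2w(\tau r)$. The derivative of this potential at $\tau=1$ is $P(r)=2w(r)+rw'(r)$. Let $X$ be the centered version of $\sum_{j=1}^N\sum_rP(x_{j+r}-x_j)$, and let $\cL F=-X$. First and second order perturbation theory at $\tau=1$ give
\begin{align*}
2\sigma_N+\ell\sigma_N'&=\bE\sum_rP(d_r),\\
2\sigma_N+4\ell\sigma_N'+\ell^2\sigma_N''&=\bE\sum_r\big(2w(d_r)+4d_rw'(d_r)+d_r^2w''(d_r)\big)-\bE|\partial_0F|^2.
\end{align*}
Since $\sigma_N=\bE[u_0^2/2+\sum_rw(d_r)]$, it follows that
\begin{align*}
\ell^2\sigma_N''=3\bE u_0^2+\bE\sum_rd_r^2w''(d_r)-\bE|\partial_0F|^2.
\end{align*}
For the response $\xi$ to $X$, \eqref{e:response} gives $\bE|\partial_0F|^2=\cE(\xi,\xi)=\bE\sum_rP'(d_r)(\xi_r-\xi_0)$. Cauchy--Schwarz yields a bound of Brascamp--Lieb type \cite{BL},
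\begin{align*}
\bE|\partial_0F|^2\le\bE\sum_r\frac{P'(d_r)^2}{w''(d_r)}.
\end{align*}
Here $P'$ vanishes wherever $w''$ does, and we read $0/0$ as zero. The kinetic energy is at least that of the free Fermi sea, so $3\bE u_0^2\ge\pi^2\rho^2(1-N^{-2})$. Therefore
\begin{align*}
\ell^2\sigma_N''\ge\pi^2\rho^2(1-N^{-2})+\bE\sum_r\Upsilon_w(d_r),\qquad\Upsilon_w(r)=6r|w'(r)|-\frac{9w'(r)^2}{w''(r)}.
\end{align*}
As $w''$ is nonincreasing, $w(r)\ge\int_0^\infty(|w'(r)|-tw''(r))_+\rd t=w'(r)^2/(2w''(r))$. So $\Upsilon_w+18w\ge0$. We apply Fatou's lemma to this function, and use Propositions \ref{p:limit} and \ref{p:mode}, to get
\begin{align}\label{e:speed}
\sfc^2\ge\pi^2\rho^2+\bE\sum_r\Upsilon_v(d_r^*).
\end{align}
By \eqref{e:steep}, $v''>0$ and $v'<0$ everywhere, and $\Upsilon_v=3|v'|(2rv''+3v')/v''>0$.
\end{proof}

\section{Examples}\label{s:examples}

Below, $\lambda>0$ is a coupling constant.

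\subsection{Power Laws and Screened Coulomb Potentials}

For $v(r)=\lambda r^{-s}$ with $s>1$, Assumption \ref{a:v} holds, and $2rv''+3v'=\lambda s(2s-1)r^{-s-1}>0$. This includes dipolar ($s=3$) and van der Waals ($s=6$) repulsion.

The Yukawa potential $v(r)=\lambda e^{-\mu r}/r$, with $\mu>0$, is completely monotone and satisfies Assumption \ref{a:v}. Moreover, $2rv''+3v'=\lambda(1+\mu r+2\mu^2r^2)e^{-\mu r}r^{-2}>0$.

A Coulomb potential screened by a metallic gate is $v(r)=\lambda(r^{-1}-(r^2+D^2)^{-1/2})$, with $D>0$. In terms of $z=r(r^2+D^2)^{-1/2}\in(0,1)$,
\begin{align*}
r^2v'=-\lambda(1-z^3),\qquad r^3v''=\lambda(2+z^3-3z^5),\qquad r^4v'''=-\lambda(6+9z^5-15z^7).
\end{align*}
So $v'''<0$ and $rv''>2|v'|$, and Assumption \ref{a:v} holds with $\sfs=3$.

In each of these cases, Theorem \ref{t:main} shows that the momentum distribution has no jump, for all $\lambda>0$ and $\rho>0$.

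\subsection{Bounded Potentials at Strong Coupling}

The potential $v(r)=\lambda(1+r)^{-s}$ with $s>1$ satisfies Assumption \ref{a:v}, but not \eqref{e:steep}. By \eqref{e:abar} and Cauchy--Schwarz,
\begin{align*}
\sigma''(1/\rho)\ge\big(\bE[1/v''(g_0^*)]\big)^{-1}=\frac{\lambda s(s+1)}{\bE(1+g_0^*)^{s+2}}.
\end{align*}
The moment bounds on $g_0$ in Lemma \ref{l:rigid} used only log-concavity, so the denominator is bounded in terms of $s$ and $\rho$ alone. Hence $\sfc>\pi\rho$ for all $\lambda\ge\lambda_0(s,\rho)$. For these couplings, Theorem \ref{t:general} excludes a jump at every momentum.

\end{document}
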